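\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\wy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Exact Gevrey radius and lifespan for the Prandtl equations]{Exact Gevrey radius and lifespan for the Prandtl equations with non-degenerate critical points}
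\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which the two-dimensional Prandtl equations lose Gevrey~2 regularity. Let $u^s$ be a shear flow with one non-degenerate critical point $y=a(t)$ for $0\le t\le T$, and let $\Lambda(T)=\frac14\int_0^T|\p_y^2u^s(t,a(t))|^{1/2}dt$. All sufficiently small perturbations of Gevrey radius $r_0^2$ generate a Gevrey~2 solution on $[0,T]$ if and only if $\Lambda(T)<r_0$. They all retain the radius $r_1^2$ if and only if $r_1<r_0-\Lambda(T)$. This identifies the optimal time and radius in the well-posedness theorem of W.-X. Li and T. Yang. For solutions of any size, with no assumption on the critical points, we bound the local radius from below through a transport inequality on the critical set. This bound is optimal along a dominant curve of non-degenerate critical points.
\end{abstract}

\maketitle

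\section{Introduction and main results}

The Prandtl equations govern the velocity $(u,v)$ in the thin layer that a slightly viscous fluid forms along a wall. For an outer flow of constant speed $U$ they read
\begin{equation}\label{prandtl}
\left\{\begin{aligned}
&P(u):=\p_tu+u\p_xu+v\p_yu-\p_y^2u=0,\qquad t>0,\ x\in\R,\ y>0,\\
&v=-\p_y^{-1}\p_xu,\qquad u|_{y=0}=0,\qquad \lim_{y\to+\infty}u=U,\qquad u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
where $\p_y^{-1}=\int_0^y$. The term $v\p_yu$ costs one tangential derivative, which the diffusion does not restore.

For data that are monotone in $y$, this loss is removed by the Crocco transformation \cite{OS} or by a cancellation \cite{AWXY,MW}. For general data, Sammartino and Caflisch \cite{SC} solved the problem in analytic spaces. G\'erard-Varet and Masmoudi \cite{GM} treated the Gevrey class $7/4$ when the critical points form a non-degenerate curve, and Li and Yang \cite{LY} reached the index $2$ for small perturbations of a shear flow with a non-degenerate critical point. The structural assumption was then removed by Dietert and G\'erard-Varet \cite{DG}, and in three dimensions by Li, Masmoudi and Yang \cite{LMY}. Global solutions for small Gevrey~2 data were constructed in \cite{WWZ}. In the other direction, G\'erard-Varet and Dormy \cite{GD} found that a non-degenerate critical point amplifies the tangential frequency $k$ at a rate proportional to $\sqrt k$. De Anna and Kortum \cite{DK1} described these modes explicitly by means of the harmonic oscillator.

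The local Gevrey~2 theorems provide \emph{some} time of existence and \emph{some} smaller radius. It is observed in \cite{DG} that the instability forces a loss of radius, but to our knowledge the two sides have not been matched. Even for the linearization around a time-dependent shear flow, the exact growing solutions of \cite{DK2} are followed only for $t\lesssim k^{-1/4}$, because the available upper bound for the growth rate exceeds the rate of the mode. In this paper we match the two sides for the nonlinear equation. We begin with the function spaces.

\begin{definition}[Gevrey norms in the tangential variable]\label{defnorm}
Fix $\gamma\in(1,2)$ and let $Q=[0,T]\times\R\times[0,\infty)$. A \emph{radius function} is a bounded function $r\in C^1([0,T]\times\R)$ with $\inf r>0$ whose first derivatives are bounded and uniformly continuous. With $c_m=c_m(r)=(r^m/m!)^2$ and $\wy=(1+y^2)^{1/2}$ we put
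\begin{gather*}
|f|_r=\sup_{m\ge0}\sup_Q c_m|\p_x^mf|,\qquad \norm f_r=|\wy^\gamma f|_r,\\
\norm f_{r,k}=\sum_{j\le k}\norm{\p_y^jf}_r,\qquad
\sem u_r=\norm{\p_xu}_r+\norm{\p_yu}_{r,2}.
\end{gather*}
Finiteness of a norm includes the uniform continuity of the derivatives of $f$ that occur in it. The same notation is used at a fixed time, and $|f|_{r,V}$ means that the supremum is restricted to a set $V$. We denote by $Y_r$ the Banach space of functions $w_0(x,y)$ with $\norm{w_0}_{r,3}<\infty$ and $w_0=\p_y^2w_0=0$ at $y=0$, where $r$ is taken at $t=0$.
\end{definition}

The Gevrey radius in the usual sense is $\rho=r^2$. A \emph{datum} is a function $u_0$ with $u_0=\p_y^2u_0=0$ at $y=0$ and $\sem{u_0}_r<\infty$ for some constant $r>0$. A \emph{solution} on $[0,T]$ always means a classical solution of \eqref{prandtl} with $\sem u_r<\infty$ for some constant $r>0$. Its limit as $y\to\infty$ is automatically a constant, determined by $u_0$.

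A \emph{shear flow} is a solution $u^s(t,y)$ independent of $x$, so that it solves the heat equation. We associate with it the functions
\begin{equation}\label{Lambda}
\kappa(t)=\sup\big\{|\p_y^2u^s(t,y)|^{1/2}:\ y\geq0,\ \p_yu^s(t,y)=0\big\},\qquad \Lambda(T)=\frac14\int_0^T\kappa(t)\,dt,
\end{equation}
with $\sup\emptyset=0$. The negative results use the following condition, which is part of \cite[Assumption 1.1]{LY}.

\begin{assumption}[One non-degenerate critical point]\label{ass}
The function $\p_yu^s(0,\cdot)$ has exactly one zero $y_0$ in $[0,\infty)$. Moreover $y_0>0$ and $\p_y^2u^s(0,y_0)\ne0$.
\end{assumption}

\begin{proposition}[Critical point of the shear flow]\label{shear}
Under Assumption \ref{ass} there are $t_1\in(0,\infty]$ and $a\in C^1([0,t_1))$, $a>0$, with the following properties. For $t<t_1$ the only critical point of $u^s(t,\cdot)$ is $a(t)$, and it is non-degenerate. For $t\ge t_1$ the profile is monotone.
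\end{proposition}

The short proof is in Section \ref{secmain}. Our main result is the following.

\begin{theorem}\label{main}
Let $u^s$ be a shear flow and $r_0,r_1,T>0$. Consider \eqref{prandtl} with $u_0=u^s(0)+w_0$.
\begin{enumerate}[(i)]
\item If $r_1<r_0-\Lambda(T)$, there are $\eta,C>0$ such that every $w_0\in Y_{r_0}$ with $\norm{w_0}_{r_0,3}\le\eta$ generates a unique solution on $[0,T]$, and $\norm{u-u^s}_{r_1,3}\le C\norm{w_0}_{r_0,3}$.
\end{enumerate}
Suppose in addition that Assumption \ref{ass} holds and $T<t_1$.
\begin{enumerate}[(i),start=2]
\item If $r_1\ge r_0-\Lambda(T)>0$, there are arbitrarily small $w_0\in Y_{r_0}$ whose solution exists on $[0,T]$ and satisfies $|u(T)|_{r_1}=\infty$.
\item If $\Lambda(T)\ge r_0$, there are arbitrarily small $w_0\in Y_{r_0}$ for which there is no solution on $[0,T]$. More precisely, the solution exists on $[0,T']$ for all $T'<T$ and has a limit $u(T)$ that is smooth in $x$, but $|u(T)|_r=\infty$ for every $r>0$.
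\end{enumerate}
\end{theorem}

\begin{remark}\label{remmain}
(i) If $\Lambda(T_*)=r_0$ for some $T_*<t_1$, the shortest lifespan over the ball of radius $\eta$ in $Y_{r_0}$ tends to $T_*$ as $\eta\to0$. The norm $|\cos kx|_r$ is of order $k^{-1/2}e^{2r\sqrt k}$. The loss $\Lambda$ therefore corresponds to the growth rate $\frac12\kappa(t)\sqrt k$, which is the rate of the modes of \cite{GD,DK1}.

(ii) Let $X_{\rho,\sigma}$ be the spaces of \cite{LY}, and take $\gamma$ close to $1$. The shear flows of \cite{LY} are admissible here. By the Sobolev inequality, the compatible data in $X_{\rho,2}$ embed in $Y_r$ for $r^2<\rho$, and those in $X_{\rho,\sigma}$, $\sigma<2$, embed in every $Y_r$. The solutions of \cite{LY} are solutions in our sense. When the inequalities $\geq$ in parts (ii) and (iii) are strict, the counterexamples can be taken small in $X_{\rho,2}$ for any $\rho<r_0^2$; see Remark \ref{remX}. So for small data in $X_{\rho_0,2}$ the threshold for the radius $\rho$ on $[0,T]$ is
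\[
\sqrt\rho=\sqrt{\rho_0}-\Lambda(T).
\]
Note that our positive estimates are in the norms of Definition \ref{defnorm}, and not in the $L^2$-based norms of $X_{\rho,2}$.
\end{remark}

Theorem \ref{main} comes from a law that holds for general solutions. For a radius function $r$ define
\begin{equation}\label{H}
H[u,r]=\p_tr+u\,\p_xr-\tfrac12(\p_xu)\,r+\tfrac14|\p_y^2u|^{1/2}.
\end{equation}
We call $r$ a \emph{strict subsolution} for $u$ if, for some $\nu\in(0,1]$,
\begin{equation}
H[u,r]\le-\nu\quad\text{at every point of $Q$ where }|\p_yu|\le\nu. \tag{$S_\nu$}
\end{equation}
This restricts $r$ only at the critical points of $u$ and at $y=\infty$.

\begin{theorem}[General data]\label{general}
\begin{enumerate}[(i)]
\item Every datum generates a solution for a short time. There is at most one solution on any interval $[0,T]$.
\item Let $\bar u$ be a solution on $[0,T]$ and $r$ a strict subsolution for $\bar u$ with $\sem{\bar u(0)}_r<\infty$. Then $\sem{\bar u}_{\theta r}<\infty$ for all $\theta\in(0,1)$.
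\item In the situation of (ii), for each $\theta\in(0,1)$ there are $\eta,C>0$ such that every datum $\bar u(0)+w_0$ with $w_0\in Y_r$ and $\norm{w_0}_{r,3}\le\eta$ generates a solution on $[0,T]$. Any two of these solutions satisfy $\norm{u-\tilde u}_{\theta r,3}\le C\norm{w_0-\tilde w_0}_{r,3}$.
\end{enumerate}
\end{theorem}

Part (i) is the analogue in our spaces of the results of \cite{DG,LMY}. The point of (ii) and (iii) is that the admissible radius depends only on the pointwise values in \eqref{H}, and not on any Gevrey norm. The next theorem shows that \eqref{H} cannot be improved.

\begin{theorem}[Optimality]\label{optimal}
Let $\bar u$ be a solution on $[0,T]$ and $r$ a radius function with $r(0,\cdot)\equiv r_0$ and $\sem{\bar u(0)}_{r_0}<\infty$. Suppose that there are $\nu,l>0$ and a continuous function $a(t,x)\ge l$ such that
\begin{enumerate}[(a)]
\item $\p_y\bar u=0$ and $H[\bar u,r]=0$ on $\Gamma=\{y=a(t,x)\}$;
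\item $|\p_y^2\bar u|\ge\nu$ in the strip $|y-a(t,x)|\le l$;
\item $H[\bar u,r]\le-\nu$ at the points outside this strip where $|\p_y\bar u|\le\nu$.
\end{enumerate}
Let $0<\eps<\inf r$, and let $V$ be a neighbourhood of a point $(x_T,a(T,x_T))$. Then there are $C>0$ and an open ball centred at $0$ in $Y_{r_0}$ such that, for every $w_0$ in this ball, the datum $\bar u(0)+w_0$ generates a solution on $[0,T]$ with $\norm{u-\bar u}_{r-\eps,3}\le C\norm{w_0}_{r_0,3}$. For all $w_0$ outside a meagre subset of the ball,
\[
|u(T)|_{r+\eps,V}=\infty .
\]
\end{theorem}

\begin{remark}
No smallness of $\bar u$ is needed, and other critical points are allowed if they satisfy (c). We do not determine the exact law when the dominant role passes from one critical point to another. We also do not treat non-constant outer flows or $T=\infty$.
\end{remark}

\noindent{\bf The methodology.} The proof has three parts.

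(i) We use the auxiliary functions $\U$ and $\lambda$ of Li, Masmoudi and Yang \cite{LMY}, which build on an idea of Dietert and G\'erard-Varet \cite{DG}. With a small change in their definition, the linearization around any exact solution becomes a purely local system.

(ii) In place of an energy estimate, we take an order $m$ and a point at which the Gevrey norm is nearly attained, and we rescale around it. In the limit $m\to\infty$ all tangential derivatives and antiderivatives are bounded, so by a theorem of Roe \cite{Roe} a single frequency survives. The limit problem is then either damped by shear or is a complex harmonic oscillator whose top growth exponent is a positive multiple of $H$. This oscillator is familiar from \cite{DK1} and from the study of enhanced dissipation, see for instance \cite{AB}. The same limit gives both the upper and the lower bounds.

(iii) We pass to the nonlinear equation by Newton's method in a scale of spaces, as in \cite{Moser}; a Nash--Moser scheme was used for monotone Prandtl flows in \cite{AWXY}. The iteration gives up an arbitrarily small part of the radius.

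Section \ref{seclin} states the uniform linear estimate and Section \ref{secproof} proves it. Section \ref{secex} solves the linearized equation. Theorems \ref{general} and \ref{optimal} are proved in Section \ref{secgen}, and Theorem \ref{main} in Section \ref{secmain}. Elementary inequalities and identities are collected in the appendices.

\section{Linearized Prandtl equation and uniform estimates in Gevrey norm}\label{seclin}

We write $f^{(m)}=\p_x^mf$, and the subscripts $t,x,y$ denote derivatives. An \emph{approximate solution} is a function $u$ on $Q$ such that $u$ and its residual $E=P(u)$ vanish at $y=0$, and
\[
\M_r(u):=\sem u_r+\norm E_{r,2}<\infty
\]
for some constant $r>0$. For such $u$ we set
\[
\omega=u_y,\qquad L=\p_t+u\p_x+v\p_y-\p_y^2,\qquad \mathfrak e(u)=\sup_Q\wy^\gamma|E_y|.
\]
Then $L\omega=E_y$, and $\omega_y=0$ at $y=0$. A bound for $\M_r(u)$ bounds $|u|_r$ and $|v|_r$. By the equations for $u$ and $\omega$, it also bounds the Lipschitz norms of $u,u_x,\omega$ in $(t,x,y)$. Since $\omega_{xy}$ and $\omega_{yy}$ are bounded, interpolation then bounds $\omega_y$ in $C^{1/2}$.

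The linearized equation is
\begin{equation}\label{lin}
(L+u_x)w+z\omega=f,\qquad z=-\p_y^{-1}w_x,\qquad w|_{y=0}=0,\qquad w|_{t=0}=w_0,
\end{equation}
where we always assume $f|_{y=0}=0$. We study it through the following system for $\Phi=(\lambda,\U)$:
\begin{equation}\label{sys}
\left\{\begin{aligned}
&(L+u_x)\lambda=2\omega_y\U-E_y\,\p_y^{-1}\U+f,\qquad L\U=\lambda_x,\\
&\lambda|_{y=0}=\U_y|_{y=0}=0.
\end{aligned}\right.
\end{equation}
By Lemma \ref{identities}, if $\Phi$ solves \eqref{sys} with $\Phi(0)=(w_0,0)$, then
\begin{equation}\label{wdef}
w=\lambda+\omega\,\p_y^{-1}\U
\end{equation}
solves \eqref{lin}.

\begin{definition}
For a pair $\Phi=(\lambda,\U)$ and a radius function $r$ we put
\[
N_m^0[\Phi]=\sup_Q\wy^\gamma c_m\Big(|\lambda^{(m)}|+\frac{|\U^{(m)}|}{m+1}\Big),\qquad
N_m=N^0_m[\Phi]+\frac{N_m^0[\Phi_y]}{m+1},\qquad \tn\Phi_r=\sup_{m\geq 0}N_m .
\]
\end{definition}

We extend Dirichlet unknowns oddly and Neumann unknowns evenly to $y\in\R$. In $L$ we extend $u$ evenly and $v$ oddly. Solutions of \eqref{sys} have $\tn\Phi_r<\infty$ for some $r$ and satisfy Duhamel's formula for $\p_t-\p_y^2$. The extended source terms are H\"older continuous in $y$, so these solutions are classical for $t>0$.

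Besides $(S_\nu)$ we need a condition that allows exactly one growing mode:
\begin{equation}
\text{wherever }|\omega|\le\nu,\quad\text{either }\ H[u,r]\le-\nu\ \text{ or }\ \nu\le H[u,r]\le\tfrac12|\omega_y|^{1/2}-\nu. \tag{$D_\nu$}
\end{equation}

\begin{theorem}[Uniform estimates]\label{uniform}
Let $M\ge1$, $\nu\in(0,1]$ and a modulus of continuity be given. There are $\eps_0\in(0,\frac15)$ and $C$ with the following property. Let $u$ be an approximate solution and $r$ a radius function such that $\nabla r$ has the given modulus and
\begin{equation}\label{bounds}
T\le M,\qquad M^{-1}\le r\le M,\qquad|\nabla r|\le M,\qquad \M_{4r/5}(u)\le M.
\end{equation}
Suppose that $\mathfrak e(u)\le\eps_0$ and that $\Phi$ solves \eqref{sys} with $\tn\Phi_{(1-\eps_0)r}<\infty$. Put
\[
B=\norm f_r+\big(1+\M_r(u)\big)\tn\Phi_{4r/5}.
\]
\begin{enumerate}[(i)]
\item If $(S_\nu)$ holds, then $\tn\Phi_r\le C\big(\tn{\Phi(0)}_r+B\big)$.
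\item If $(D_\nu)$ holds and $\M_r(u)\le M$, then
\[
\tn\Phi_r\le C\big(\tn{\Phi(0)}_r+B+|w(T)|_{r,\Sigma}+|w_y(T)|_{r,\Sigma}\big).
\]
Here $w$ is given by \eqref{wdef}, and $\Sigma$ is the set where $|\omega|\le\nu$ and $H[u,r]>0$ at time $T$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{uniform}}\label{secproof}

\subsection{Preliminaries}
For $0\le\eps\le1/20$ we define
\[
N_m^*=\sup_{j\ge0}e^{-\eps|j-m|}N_j .
\]

\begin{lemma}[Commutators]\label{comm}
Suppose that $M^{-1}\le r\le M$ and $\M_{4r/5}(u)\le M$, and let $\Phi$ solve \eqref{sys}. Then
\begin{equation}\label{eqm}
(L+mu_x)\lambda^{(m)}=2\omega_y\U^{(m)}+R_m,\qquad (L+mu_x)\U^{(m)}=\lambda^{(m+1)}+R_m',
\end{equation}
where, with $C=C(M)$,
\begin{equation}\label{rem}
\wy^\gamma c_m\Big(|R_m|+\frac{|R_m'|}{m+1}\Big)\le C\big(1+m\,\mathfrak e(u)\big)N_m^*+CB.
\end{equation}
If moreover $r_t\le M$, then for $0<\delta\le1$,
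\begin{equation}\label{dy}
N_m\le C\delta^{-1}N_m^0[\Phi]+C\delta(N_m^*+B)+C\tn{\Phi(0)}_r .
\end{equation}
\end{lemma}

\begin{proof}
With $F=\p_y^{-1}\U$ we have
\begin{multline*}
R_m=-\sum_{i\ge2}\binom mi u^{(i)}\lambda^{(m-i+1)}
+\sum_{i\ge1}\binom mi\big(2\omega_y^{(i)}\U^{(m-i)}-v^{(i)}\lambda_y^{(m-i)}\big)\\
-(u_x\lambda)^{(m)}-(E_yF)^{(m)}+f^{(m)},
\end{multline*}
and
\[
R_m'=-\sum_{i\ge2}\binom miu^{(i)}\U^{(m-i+1)}-\sum_{i\ge1}\binom miv^{(i)}\U_y^{(m-i)}.
\]
We use $\binom mic_m=\binom mi^{-1}c_ic_{m-i}$, where $i$ is the number of derivatives on the coefficient.

Let $i\le m/2$. The $i$-th derivative of a coefficient, multiplied by $c_i$, is at most $C(25/16)^i$, and $N_{m-i}+N_{m-i+1}\le Ce^{\eps i}N_m^*$. Note that $\frac{25}{16}e^\eps\le\frac74$. Relative to $\lambda$ in the first equation and to $\U$ in the second, the extra $x$-derivative costs $C(m+1)^2$ and occurs only for $i\ge2$. The factors $\lambda_y$, $\U$, $F$ in $R_m$ and $\U_y$ in $R_m'$ cost $C(m+1)$. They occur only for $i\ge1$, except in the term $E_yF^{(m)}$. By Lemma \ref{ineq}(i), all these terms are bounded by $C(1+m\mathfrak e(u))N_m^*$.

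Let $i>m/2$ and $j=m-i$. The coefficient is now bounded through $\M_r(u)$, and the other factor by $C(j+1)^3(25/16)^j\tn\Phi_{4r/5}$. By Lemma \ref{ineq}(i), these terms sum to at most $CB$. This proves \eqref{rem}.

It follows from \eqref{eqm} and \eqref{rem} that
\begin{equation}\label{source}
N_m^0\big[(\p_t-\p_y^2)\Phi\big]\le C(m+1)^2N_m^*+CB .
\end{equation}
For each $x$, apply Lemma \ref{heat}(i) with $h=\delta/(m+1)$. Since $c_m(r(t,x))\le Cc_m(r(t',x))$ for $0\le t-t'\le h^2$, we obtain \eqref{dy}.
\end{proof}

\subsection{Rescaling}\label{secresc}
Consider a sequence of quadruples $(u,r,\Phi,f)$ satisfying \eqref{bounds} and \eqref{sys}, with the same $M$ and the same modulus. We omit the index $n$ of the sequence where possible. Suppose that there are integers $m\to\infty$ and numbers $\eps\to0$ such that
\begin{equation}\label{seq}
N_m^*\le1,\qquad B\to0,\qquad\mathfrak e(u)\to0 .
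\end{equation}
Let $P_n=(t_n,x_n,y_n)\in Q$ and $r_n=r(t_n,x_n)$. Define $h>0$ by
\[
h^3m^2\big(|\omega(P_n)|+h\big)=1,
\]
so that $cm^{-2/3}\le h\le m^{-1/2}$. Let $X'(t)=u(t,X(t),y_n)$ with $X(t_n)=x_n$, and introduce the variables $(s,\xi,\zeta)$ by
\[
t=t_n+h^2s,\qquad x=X(t)+r_n^2m^{-2}\xi,\qquad y=y_n+h\zeta .
\]
Let $d_n$ be the value of $2(r_t+ur_x)/r$ at $P_n$. For each $j\in\mathbb Z$ and large $n$, put
\[
\Psi_j^n(s,\xi,\zeta)=\langle y_n\rangle^\gamma c_m(r_n)\Big(\frac{r_n}m\Big)^{2j}e^{mh^2d_ns}\,\big(\lambda^{(m+j)},\,m^{-1}\U^{(m+j)}\big)(t,x,y).
\]
Then $\p_\xi\Psi_j^n=\Psi_{j+1}^n$. After extracting a subsequence we may assume that $d_n$ converges and
\[
mh^2\to\alpha,\quad h^3m^2\omega(P_n)\to b,\quad\omega_y(P_n)\to\beta,\quad r_n\to\varrho,\quad H[u,r](P_n)\to H .
\]
We may also assume that the ranges of $s$ and $\zeta$ converge to intervals $[s_-,s_+]$ and $[\zeta_0,\infty)$, with possibly infinite endpoints. We have $\alpha^2+|b|=1$. If $\alpha>0$, then $\omega(P_n)=O(h)$. If $\zeta_0$ is finite, then $y_n\to0$ and hence $\beta=0$.

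\begin{lemma}[The limit]\label{limit}
Suppose that either $s_-=-\infty$, or the values of each $\Psi^n_j$ at $t=0$ converge locally uniformly. Then, along a subsequence, $\Psi_0^n\to\Re(\psi(s,\zeta)e^{i\xi})$ locally uniformly up to the boundary. The function $\psi=(\psi_1,\psi_2)$ is bounded and solves
\begin{equation}\label{model}
\Big(\p_s-\p_\zeta^2+\frac i{\varrho^2}\big(b\zeta+\tfrac12\alpha^2\beta\zeta^2\big)-\alpha\mu\Big)\psi
=\alpha\begin{pmatrix}0&2\beta\\ i\varrho^{-2}&0\end{pmatrix}\psi,\qquad
\mu=\frac{2H}\varrho-\frac{|\beta|^{1/2}}{2\varrho},
\end{equation}
with $\psi_1=\p_\zeta\psi_2=0$ at $\zeta=\zeta_0$ if $\zeta_0$ is finite. If $s_-=-\infty$, each $\p_\zeta\Psi_j^n$ is locally bounded uniformly in $n$.
\end{lemma}

\begin{proof}
All estimates below are for fixed $j$ and bounded $(s,\xi,\zeta)$. We have
\[
2m\log\big(r(t,x)/r_n\big)=mh^2d_ns+o(1),\qquad \frac{(m+j)!}{m!\,m^j}\to1,\qquad N_{m+j}\le e^{\eps|j|}.
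\]
Hence $|\Psi_j^n|\le1+o(1)$ and $h|\p_\zeta\Psi_j^n|\le Ch^2m\le C$.

In the new variables, $h^2L=\p_s+A_n\p_\xi+hv\p_\zeta-\p_\zeta^2$, where
\[
A_n=h^2m^2r_n^{-2}\big(u(t,x,y)-u(t,X(t),y_n)\big).
\]
Since $\omega(t,x,y_n)=\omega(P_n)+O(h^2)$ and $\omega_y$ is H\"older continuous,
\[
u(t,x,y)-u(t,X(t),y_n)=\omega(P_n)h\zeta+\tfrac12(\beta+o(1))h^2\zeta^2+O(h^3+m^{-2}).
\]
Thus $A_n\to\varrho^{-2}(b\zeta+\frac12\alpha^2\beta\zeta^2)$. By \eqref{rem} and \eqref{seq}, the remainders in \eqref{eqm} contribute $O(h^2+\mathfrak e(u))=o(1)$ after rescaling. The quantity $d_n-u_x(P_n)$ tends to $\mu$ by \eqref{H}. Writing $\Psi_{j,1}^n$ and $\Psi^n_{j,2}$ for the two components, we obtain
\[
(\p_s-\p_\zeta^2-\alpha\mu)\Psi_j^n+A_n\Psi^n_{j+1}+hv\p_\zeta\Psi^n_j
=\alpha\big(2\beta\Psi^n_{j,2},\ \varrho^{-2}\Psi^n_{j+1,1}\big)+o(1).
\]
In particular $(\p_s-\p_\zeta^2)\Psi_j^n$ is locally bounded. The regularity theory of the one-dimensional heat equation gives local H\"older bounds in $(s,\zeta)$ for $\Psi_j^n$ and $\p_\zeta\Psi_j^n$ away from $t=0$. It also gives equicontinuity of $\Psi_j^n$ up to $t=0$ when the initial values converge. Equicontinuity in $\xi$ follows from the bound on $\Psi_{j+1}^n$. A diagonal subsequence converges to functions $\Psi_j$ with $\p_\xi\Psi_j=\Psi_{j+1}$ and $|\Psi_j|\le1$ for all $j\in\mathbb Z$. The term $hv\p_\zeta\Psi^n_j=\p_\zeta(hv\Psi^n_j)+h^2u_x\Psi^n_j$ tends to zero in distributions.

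Roe's theorem \cite{Roe} states that if a uniformly bounded sequence $(g_j)_{j\in\mathbb Z}$ of real functions on $\R$ satisfies $g_j'=g_{j+1}$, then $g_0$ is a linear combination of $\cos\xi$ and $\sin\xi$. Therefore $\psi=(\Psi_0-i\Psi_1)e^{-i\xi}$ is independent of $\xi$, and \eqref{model} follows.
\end{proof}

\subsection{The limit problem}
When $\alpha\beta\ne0$ we put $\zeta_*=-b/(\alpha^2\beta)$.

\begin{lemma}[Bounded solutions]\label{liouville}
Let $\psi$ be as in Lemma \ref{limit}. Then $\psi=0$ in each of the following cases:
\begin{enumerate}[(a)]
\item $s_->-\infty$ and $\psi(s_-)=0$;
\item $s_-=-\infty$ and $\alpha=0$;
\item $s_-=-\infty$, $\alpha>0$ and $H<0$;
\item $s_-=-\infty$, $\alpha>0$, $0<H<\frac12|\beta|^{1/2}$, and either $s_+=\infty$ or $\psi_1(s_+,\zeta_*)=0$.
\end{enumerate}
Moreover, if $\alpha>0$, $\beta\ne0$, $H>0$ and $[s_-,s_+)=[0,\infty)$, then $\psi(0)$ is not a constant $(A,0)$ with $A\ne0$.
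\end{lemma}

\begin{proof}
The potential in \eqref{model} is purely imaginary, so $(\p_s-\p_\zeta^2)|\psi|^2\le C|\psi|^2$. Also $\p_\zeta|\psi|^2=0$ at a finite $\zeta_0$. The maximum principle gives (a), and also uniqueness of bounded solutions.

\underline{\it The case $\alpha=0$.} Here $|b|=1$, and each component $\varphi$ solves $(\p_s-\p_\zeta^2+ib\varrho^{-2}\zeta)\varphi=0$. Suppose that $\sup|\varphi|=1$, and choose $(s_k,\zeta_k)$ with $|\varphi(s_k,\zeta_k)|\to1$. The functions $e^{ib\varrho^{-2}\zeta_ks}\varphi(s+s_k,\zeta+\zeta_k)$ solve the same equation. A subsequence converges for $s\le0$ to a solution $\tilde\varphi$, on a line or a half-line, with $|\tilde\varphi|\le1=|\tilde\varphi(0,0)|$. Now
\[
(\p_s-\p_\zeta^2)|\tilde\varphi|^2=-2|\p_\zeta\tilde\varphi|^2 .
\]
The strong maximum principle, after even reflection if necessary, gives $|\tilde\varphi|\equiv1$ and $\p_\zeta\tilde\varphi\equiv0$. Then $\p_s\tilde\varphi=-ib\varrho^{-2}\zeta\tilde\varphi$, which is impossible for a nonzero function independent of $\zeta$. This proves (b).

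\underline{\it The case $\alpha>0$, $\beta=0$.} In (c) we have $\mu<0$ and $(\p_s-\p_\zeta^2-2\alpha\mu)|\psi_1|^2\le0$. A bounded solution for all negative times must vanish, so $\psi_1=0$. The same argument then applies to $\psi_2$.

\underline{\it The case $\alpha>0$, $\beta\ne0$.} Now $\zeta$ ranges over $\R$, and we translate so that $\zeta_*=0$. Define $p$ by
\[
p^2=\frac{i\alpha^2\beta}{2\varrho^2},\qquad\Re p=\frac{\alpha|\beta|^{1/2}}{2\varrho}>0 .
\]
The potential equals $p^2\zeta^2$ up to an imaginary constant, which we remove by a phase factor. The matrix on the right of \eqref{model}, including the factor $\alpha$, has the eigenvalues $\pm2p$ with eigenvectors $e_\pm=(1,\pm p/(\alpha\beta))$. By Mehler's formula (see \cite{Bo} for complex $p$), the semigroup $\mathcal S(s)$ generated by $\p_\zeta^2-p^2\zeta^2$ has the kernel
\[
\Big(\frac p{2\pi\sinh2ps}\Big)^{1/2}\exp\Big(-p\,\frac{(\zeta^2+\zeta'^2)\cosh2ps-2\zeta\zeta'}{2\sinh2ps}\Big).
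\]
Expanding in $e^{-2ps}$ shows that, as operators on $L^\infty$ and as $s\to\infty$,
\[
\mathcal S(s)=e^{-ps}\Pi+O(e^{-3s\Re p}),\qquad \Pi g=\Big(\frac p\pi\Big)^{1/2}e^{-p\zeta^2/2}\int_\R e^{-p\zeta'^2/2}g(\zeta')\,d\zeta' .
\]
The projection $\Pi$ satisfies $\Pi\mathcal S(s)=\mathcal S(s)\Pi=e^{-ps}\Pi$.

Write $\psi=\psi_+e_++\psi_-e_-$. Then $\psi_\pm$ evolves by $e^{(\alpha\mu\pm2p)s}\mathcal S(s)$, and $\alpha\mu=2\alpha H/\varrho-\Re p$. So the modulus of $\Pi\psi_+$ is multiplied in time $s$ by exactly $e^{2\alpha Hs/\varrho}$. The norms of $(1-\Pi)\psi_+$ and $\psi_-$ are multiplied by at most
\[
C\exp\Big(\frac{2\alpha}\varrho\big(H-\tfrac12|\beta|^{1/2}\big)s\Big).
\]
If $s_-=-\infty$ and $H<\frac12|\beta|^{1/2}$, we let the initial time tend to $-\infty$ and find that $\psi=A(s)e^{-p\zeta^2/2}e_+$, with $|A(s)|=|A(0)|e^{2\alpha Hs/\varrho}$. This gives (c) and (d). Finally, $\psi(0)=(A,0)$ gives $\psi_+(0)=A/2$, and $\Pi1\ne0$. If $H>0$, then $\Pi\psi_+$ is unbounded as $s\to\infty$, which proves the last assertion.
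\end{proof}

\subsection{Completion of the proof of Theorem \ref{uniform}}
Let $D$ be the expression in parentheses on the right side of the estimate to be proved. We claim that for some $\eps\in(0,1/20]$, depending only on $M$, $\nu$ and the modulus,
\begin{equation}\label{claim}
N_m\le\tfrac12N_m^*+\eps^{-1}D\quad\text{for all }m\ge\eps^{-1},
\end{equation}
whenever $\mathfrak e(u)\le\eps$ and $N_m^*$ is finite.

This implies the theorem with $\eps_0=\eps/4$. Indeed $(1-\eps_0)^{-2}\le e^\eps$, so every $N_i^*$ is finite. For $m<\eps^{-1}$ we have $N_m\le C\tn\Phi_{4r/5}\le CD$. Since $e^{-\eps|m-i|}N_m^*\le N_i^*$, we deduce that $N_i^*\le\frac12N_i^*+CD$ for all $i$.

Suppose that the claim fails along a sequence $\eps\to0$. After multiplying $(\Phi,f)$ by a constant, we have
\[
m\to\infty,\qquad N_m^*=1,\qquad N_m>\tfrac12,\qquad D\to0,\qquad \mathfrak e(u)\to0 .
\]
By \eqref{dy} with a small fixed $\delta$, $N_m^0[\Phi]$ stays bounded away from zero. Choose $P_n$ at which half of this supremum is exceeded. The initial values of $\Psi_j^n$ tend to zero if $s_-$ is finite, so Lemma \ref{limit} gives a limit with $\psi(0,0)\ne0$.

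By Lemma \ref{liouville}(a),(b), we must have $s_-=-\infty$ and $\alpha>0$. In particular $\omega(P_n)\to0$. Under $(S_\nu)$ we get $H\le-\nu$, which contradicts Lemma \ref{liouville}(c). This proves part (i).

Under $(D_\nu)$, the only remaining possibility is $\nu\le H\le\frac12|\beta|^{1/2}-\nu$ and $s_+<\infty$. In view of Lemma \ref{liouville}(d), it suffices to show that $\psi_1(s_+,\zeta_*)=0$. We use the identity from Lemma \ref{identities},
\begin{equation}\label{g}
\omega w_y-\omega_yw=\omega\lambda_y-\omega_y\lambda+\omega^2\U .
\end{equation}
Apply $\langle y_n\rangle^\gamma c_m(r_n)\p_x^m$ to it, and evaluate at $t=T$, $\zeta=\zeta_*$ and a fixed $\xi$. Since $\beta\ne0$, the sequence $y_n$ is bounded. At these points $\omega/h\to b/\alpha^2+\beta\zeta_*=0$, and they belong to $\Sigma$ for large $n$. So the left side is $O(D)$ by Lemma \ref{ineq}(ii).

On the right side, let $i$ be the number of derivatives that fall on the coefficients $\omega,\omega_y,\omega^2$. As in Lemma \ref{comm}, the terms with $i>m/2$ are $O(B)$, and those with $2\le i\le m/2$ are $O(1/m)$. The terms with $i=1$ are bounded by
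\[
C\big(m^{-1}h^{-1}|\p_\zeta\Psi^n_{-1}|+m^{-1}+|\omega|\big)=o(1).
\]
Up to the factor $e^{-mh^2d_ns}$, which has a positive limit, the terms with $i=0$ are
\[
\frac\omega h\,\p_\zeta\Psi^n_{0,1}-\omega_y\Psi^n_{0,1}+mh^2\Big(\frac\omega h\Big)^2\Psi^n_{0,2}\ \longrightarrow\ -\beta\,\Re\big(\psi_1(s_+,\zeta_*)e^{i\xi}\big).
\]
This limit therefore vanishes for all $\xi$, and the proof is complete. \qed

\section{Existence for the linearized Prandtl equation}\label{secex}

We first solve \eqref{sys} with a rapidly decreasing radius. Theorem \ref{uniform} will then raise the radius to any strict subsolution.

\begin{lemma}[Short time]\label{short}
Let $r_*>0$ be constant and $\M_{r_*}(u)\le M$. Suppose that $\norm f_{r_*}+\tn{\Phi(0)}_{r_*}<\infty$ and that $\Phi(0)$ satisfies the boundary conditions. For all $K\ge K_0(M,r_*)$, the system \eqref{sys} has a solution for $t\le\min(T,1/K)$ with $\tn\Phi_r<\infty$, where $r=\frac12r_*e^{-Kt}$. Solutions of \eqref{sys} are determined by their initial values.

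The same holds, with or without the weight $\wy^\gamma$, for the Dirichlet problem $(L+u_x)\varphi=f$ and for the Neumann problem $L\varphi=f$. In the latter, $f$ need not vanish at $y=0$.
\end{lemma}

\begin{proof}
Suppose that $N=\tn\Phi_r$ is finite. Since $\p_tc_m=-2Kmc_m$, Lemma \ref{comm} with $\eps=0$ shows that $L+2Km$, applied to $c_m\lambda^{(m)}$ or to $c_m\U^{(m)}/(m+1)$, is bounded by
\[
C\wy^{-\gamma}\big((m+1)N+\norm f_r\big).
\]
Here $C$ is independent of $K$. For $t\le1/K$, Lemma \ref{heat}(iii) gives
\[
N_m^0[\Phi]\le C\tn{\Phi(0)}_r+CK^{-1}(N+\norm f_r).
\]
Insert this into \eqref{dy}, and take first $\delta$ small and then $K$ large. We obtain $N\le C(\tn{\Phi(0)}_r+\norm f_r)$. Uniqueness follows by applying this estimate, with a small $r_*$, on successive intervals.

For existence, replace $L$ by $L-\iota\p_x^2$ with $0<\iota\le1$. The semigroup of $\p_y^2+\iota\p_x^2$ is bounded for the norm $\norm\cdot_{3r_*/4}$, and it gains one derivative in $x$ or $y$ at the cost $C_\iota t^{-1/2}$. So Duhamel's formula is a linear Volterra equation with an integrable kernel, and it has a solution with $\Phi,\Phi_x,\Phi_y$ bounded in this norm. Since $r$ does not depend on $x$, the preceding estimate holds uniformly in $\iota$. The functions $\Phi^{(m)}$ are then equicontinuous, and a subsequence converges as $\iota\to0$ to a solution of \eqref{sys}. The scalar problems are treated in the same way, with the coupling terms omitted.
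\end{proof}

\begin{lemma}[Uniqueness]\label{uniq}
Let $u$ be any approximate solution. If $w$ solves \eqref{lin} with $w_0=f=0$, and $\norm w_{r,3}<\infty$ for some constant $r>0$, then $w=0$.
\end{lemma}

\begin{proof}
On a short interval, use Lemma \ref{short} without the weight to solve
\[
(L+u_x)F=-z,\qquad F|_{y=0}=F|_{t=0}=0 .
\]
The odd extension of $F$ gives an even function $\U=F_y$ with $L\U=w_x-(\omega F)_x$ in distributions. By Lemma \ref{heat}(ii), $|\U_y|_{r'}<\infty$ for some $r'>0$. The right side of the equation has a finite weighted norm. By the existence and uniqueness in Lemma \ref{short}, so do $\U$ and $\U_y$, for a smaller radius and time.

By Lemma \ref{identities}, the pair $(w-\omega F,\U)$ solves \eqref{sys} with zero data. It therefore vanishes, and so does $w$. The length of the interval depends only on $r$ and on the bounds for $u$, so the argument can be repeated up to time $T$.
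\end{proof}

To propagate a large radius with constants that depend only on a smaller one, we use two radius functions at once. Let $r\le r'\le\frac54r$ and $\tau\in(0,1]$. For $\frac12\le\theta\le1$ put
\[
\norm f_{(\theta)}=\norm f_{\theta r}+\tau\norm f_{\theta r'},
\]
and define the other norms with index $(\theta)$ in the same way. By Lemma \ref{ineq}(ii),
\[
\norm{fg}_{(\theta)}\le C|f|_{(\theta)}\norm g_{(\theta)},\qquad\norm{f_x}_{(\theta-\delta)}\le C\delta^{-2}\norm f_{(\theta)} .
\]
In what follows, constants may depend on $M,\nu,T$ and on the bounds and moduli of continuity of $r,r'$ and their derivatives. They never depend on $\tau$.

\begin{proposition}\label{linear}
Let $\M_{(1)}(u)\le M$, and let $r$ and $r'$ satisfy $(S_\nu)$. There are $\eps_1,C>0$ and an absolute constant $p_0$ such that the following holds if $\mathfrak e(u)\le\eps_1$. For $w_0\in Y_{r'}$ and $\norm f_{r',2}<\infty$, the system \eqref{sys} with $\Phi(0)=(w_0,0)$ has a solution on $[0,T]$. The function \eqref{wdef} solves \eqref{lin}, and for $0<\delta\le\frac12$,
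\[
\tn\Phi_{(1)}+\delta^{p_0}\norm w_{(1-\delta),3}\le C\big(\norm{w_0}_{(1),3}+\norm f_{(1),2}\big).
\]
\end{proposition}

\begin{proof}
{\it Step (i). Existence.} Let $r_*=\inf r$ and $r^0=\frac12r_*e^{-Kt}$. For large $K$, Lemma \ref{short} gives a solution on $[0,1/K]$, and $H[u,r^0]\le-1$ there. Since $H$ is affine in the radius function, all the functions
\[
r^s=(1-s)r^0+sr',\qquad0\le s\le1,
\]
satisfy $(S_\nu)$. They also satisfy \eqref{bounds} with a common constant, because $\frac45r^s\le r$. By Theorem \ref{uniform}(i), finiteness of $\tn\Phi_{r^s}$ implies finiteness of $\tn\Phi_{r^{s'}}$ as long as $(1-\eps_0)r^{s'}\le r^s$. Finitely many steps give $\tn\Phi_{r'}<\infty$. We restart at time $1/K$ and reach $T$.

{\it Step (ii). The bound for $\Phi$.} Let $n(t)$ be the norm $\tn\Phi_r$ over $[0,t]$, and let $D=\norm{w_0}_{r,1}+\norm f_r$. For every $m_0$,
\[
\tn\Phi_{4r/5}\le(4/5)^{2m_0}\tn\Phi_r+\max_{m<m_0}N_m .
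\]
Apply Theorem \ref{uniform}(i) on $[0,t]$, and fix $m_0$ so large that the first term is absorbed. For $m<m_0$ use \eqref{source} and Duhamel's formula. This gives
\[
n(t)\le CD+C\int_0^t(t-t')^{-1/2}n(t')\,dt',
\]
and hence $n(T)\le CD$. Next apply Theorem \ref{uniform}(i) with $r'$ and multiply by $\tau$. Since $\frac45r'\le r$ and $\tau\M_{r'}(u)\le M$, we obtain the bound for $\tn\Phi_{(1)}$. By \eqref{wdef}, $\norm w_{(1-\delta)}\le C\delta^{-1}\tn\Phi_{(1)}$.

{\it Step (iii). Normal derivatives.} We have
\[
(\p_t-\p_y^2+v\p_y)w=S:=f-(uw)_x-z\omega .
\]
The functions $w$, $v$ and $S$ vanish at $y=0$. We may therefore extend them oddly and differentiate twice in $y$ without creating boundary terms. For $k=0,1,2$, the function $\varphi=\p_y^kw$ solves the same equation with a source $S_k$. This source is $\p_y^kf$ plus a sum of products. In each product, one factor is $z$ or $\p_x^i\p_y^jw$ with $i\le1$ and $j\le k$. The other is $\p_y^3u$ or $\p_x^i\p_y^ju$ with $i\le1$ and $j\le2$.

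Fix $t$ and let $J=[t-c\delta,t]\cap[0,t]$. For small $c$, the frozen function $(\theta-\delta/2)r(t,\cdot)$ lies below $\theta r$ on $J$, and likewise for $r'$. Apply Lemma \ref{heat}(ii) on $J$, in the algebra of functions of $x$ defined by the two frozen radii and $\tau$. This yields
\[
\norm{\varphi_y}_{(\theta-\delta)}\le C\delta^{-1/2}\big(\norm\varphi_{(\theta)}+\norm{S_k}_{(\theta)}+\norm{w_0}_{(\theta),3}\big).
\]
We use this for $k=0,1,2$ in turn, giving up a further $\delta$ each time for the $x$-derivatives in $S_k$. Replacing $\delta$ by a fixed fraction of itself completes the proof.
\end{proof}

\section{General initial data}\label{secgen}

We shall use the following stability property, which is immediate from \eqref{H}. If $(u,r)$ satisfies $(S_\nu)$, then $(\tilde u,\theta r)$ satisfies $(S_{\nu/2})$, provided that $\theta$ is close to $1$ and $\tilde u-u$ is uniformly small together with its derivatives $\p_x,\p_y,\p_y^2$. The same is true for $(D_\nu)$.

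\subsection{The iteration}

\begin{proposition}\label{newton}
Let $u^0$ be an approximate solution with $\M_{(1)}(u^0)\le M$, for which $r$ and $r'$ satisfy $(S_\nu)$. For each $\delta\in(0,\frac12]$ there are $\mathcal E_*,C>0$, independent of $\tau$, with the following property. If $w_0\in Y_{r'}$ and
\[
\mathcal E_0:=\norm{w_0}_{(1),3}+\norm{P(u^0)}_{(1),2}\le\mathcal E_*,
\]
then the datum $u^0(0)+w_0$ generates a solution $u$ on $[0,T]$, and $\norm{u-u^0}_{(1-\delta),3}\le C\mathcal E_0$.
\end{proposition}

\begin{proof}
We may assume that $\delta$ is small. Put $\theta_n=1-\delta+2^{-n}\delta$. Given $u^n$, let $w^n$ solve \eqref{lin} around $u^n$ with $f=-P(u^n)$. Its initial value is $w_0$ for $n=0$ and zero for $n\ge1$. Then $u^{n+1}=u^n+w^n$ satisfies
\[
P(u^{n+1})=w^nw^n_x-(\p_y^{-1}w^n_x)w_y^n,
\]
which vanishes at $y=0$. For $n\ge1$ let $\mathcal E_n=\norm{P(u^n)}_{(\theta_n),2}$.

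As long as $\mathcal E_n$ and $\sem{u^n-u^0}_{(\theta_n)}$ are small, Proposition \ref{linear} applies to $u^n$ and the pair $(\theta_nr,\theta_nr')$, with constants independent of $n$. For some $C_1\ge1$ it gives
\[
\norm{w^n}_{(\theta_{n+1}),3}+\norm{w_x^n}_{(\theta_{n+1}),3}\le C_1^{n+1}\mathcal E_n,\qquad\mathcal E_{n+1}\le CC_1^{2n+2}\mathcal E_n^2 .
\]
If $\mathcal E_*$ is small, induction shows that $\mathcal E_n\le(4C_1^2)^{-n}\mathcal E_0$ and $\sem{u^n-u^0}_{(\theta_n)}\le2C_1\mathcal E_0$. So the smallness persists. The series $\sum w^n$ converges, together with its $x$-derivative, in $\norm\cdot_{(1-\delta),3}$, and the residuals tend to zero.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
{\it Step (i). Uniqueness.} Let $u,\tilde u$ be two solutions whose data differ by an element of some $Y_r$. By the equation, $u_t$ and $\tilde u_t$ have finite weighted Gevrey norms. Hence $w=u-\tilde u$ satisfies $\norm w_{r,3}<\infty$ for some $r>0$. Since $P$ is quadratic,
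\begin{equation}\label{mean}
w\text{ solves \eqref{lin} with $f=0$ around }\tfrac12(u+\tilde u),\qquad P\big(\tfrac12(u+\tilde u)\big)=-\tfrac14(ww_x+zw_y).
\end{equation}
Uniqueness now follows from Lemma \ref{uniq}.

{\it Step (ii). Local existence.} Let $\sem{u_0}_{r_*}<\infty$. The equation is invariant under the scaling $u\mapsto\iota u(\iota t,x,\sqrt\iota y)$. For $\iota\le1$, this scaling multiplies the norm of the datum by at most $\iota^{1-\gamma/2}$. As $\gamma<2$, it suffices to solve \eqref{prandtl} on $[0,1]$ when $\sem{u_0}_{r_*}$ is small. Let $u^0$ solve the Dirichlet heat equation in $y$ with datum $u_0$. Then $\M_{r_*/2}(u^0)$ is small, and $r=r'=\frac14r_*(2-t)$ satisfies $(S_\nu)$ with a fixed $\nu$. Proposition \ref{newton} applies with $w_0=0$.

{\it Step (iii). Propagation of the radius.} We first prove the following statement. Suppose that $r\le r'\le\frac54r$ are strict subsolutions for $\bar u$, and that $\sem{\bar u}_{\theta r}$ and $\sem{\bar u(0)}_{\theta r'}$ are finite for all $\theta<1$. Then $\sem{\bar u}_{\theta r'}<\infty$ for all $\theta<1$.

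Fix $\theta<1$ close to $1$. Let $u^0=j_\iota*\bar u$, where $j_\iota$ is a mollifier in $x$ of Gevrey class $3/2$ supported in $[-\iota,\iota]$. With $\mathcal Q(u)=uu_x+vu_y$ we have
\[
P(u^0)=\mathcal Q(u^0)-j_\iota*\mathcal Q(\bar u).
\]
Thus $\M_R(u^0)<\infty$ for every constant $R$. Put $w_0=\bar u(0)-u^0(0)$. Using the bounds for a slightly larger $\theta$ and the mean value theorem, we see that $w_0\in Y_{\theta r'}$ for small $\iota$, and that
\[
\sem{u^0-\bar u}_{\theta r}+\norm{P(u^0)}_{\theta r,2}+\norm{w_0}_{\theta r,3}\to0\qquad(\iota\to0).
\]
We apply Proposition \ref{newton} to the pair $(\theta r,\theta r')$ with $M=\sem{\bar u}_{\theta r}+2$. First fix $\iota$ so that the quantities above are well below $1$ and $\mathcal E_*$. Then choose $\tau$ so small that the terms containing $\theta r'$ are also small. We obtain a solution with datum $\bar u(0)$, and it equals $\bar u$ by uniqueness. Since $\delta$ and $1-\theta$ are arbitrarily small, the statement follows.

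Now let $r$ be as in part (ii) of the theorem. Choose a constant $r_*\le\inf r$ with $\sem{\bar u}_{r_*}<\infty$ on $[0,T]$. For large $K$, the function $r^0=r_*e^{-Kt}$ is a strict subsolution on $[0,1/K]$, and so are the functions $(1-s)r^0+sr$ for $0\le s\le1$. Finitely many applications of the statement lead from $r^0$ to $r$. Restarting at time $1/K$ and repeating proves part (ii).

{\it Step (iv). Stability.} Let $\theta<\theta'<1$ with $\theta'$ close to $1$. By part (ii), Proposition \ref{newton} applies with $u^0=\bar u$ and both radii equal to $\theta'r$. It gives solutions on $[0,T]$ at distance $O(\eta)$ from $\bar u$, for a radius still larger than $\theta r$. The mean of two of them has residual $O(\eta^2)$ by \eqref{mean}. Proposition \ref{linear} and Lemma \ref{uniq} then give the Lipschitz estimate. \qed

\subsection{Proof of Theorem \ref{optimal}}
{\it Step (i). Comparison radii.} By (b) and the implicit function theorem, $a$ is Lipschitz continuous, and $|\bar u_y|\ge\nu|y-a|$ in the strip. Let $c(t,x)=\bar u(t,x,a(t,x))$. Then $c_x=\bar u_x$ on $\Gamma$, and
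\[
H[\bar u,r-q]=-\mathcal Dq\quad\text{on }\Gamma,\qquad\mathcal Dq:=q_t+cq_x-\tfrac12c_xq .
\]
By (c) and uniform continuity, $r-q$ is a strict subsolution whenever $q$ is small in $C^1$, has uniformly continuous derivatives, and satisfies $\inf\mathcal Dq>0$.

Choose $l'<l$ such that $V$ contains the part $|x-x_T|\le l'$ of the strip
\[
\Sigma'=\{(x,y):|y-a(T,x)|\le l'\}.
\]
Let $X'=c(t,X)$ with $X(T)=x_T$, and put $x_0=X(0)$ and $K=1+\sup|\bar u_x|$. Let $\vartheta\geq0$ be smooth, even, non-increasing on $\R_+$, equal to $1$ near $0$ and supported in $[-1,1]$. Define
\[
q(t,x)=e^{Kt}\vartheta\big(e^{K(T-t)}(x-X(t))/l'\big).
\]
The quantity $c(t,x)-c(t,X)-K(x-X)$ has the sign of $X-x$. It follows that $\mathcal Dq\ge0$. Also $\mathcal De^{Kt}\ge1$.

Take $\delta>0$ small, $\delta'=\delta/(10r_0)$, and $0<\delta''\le\min(\delta,\eps)$ with $2\delta''e^{KT}\le\delta'\inf r$. Put
\[
r^-=r-\delta q-\delta''e^{Kt},\qquad r^+=(1-\delta')r .
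\]
Then $r^-$ and $r-\delta''e^{Kt}$ are strict subsolutions. On $\Gamma$ we have $H[\bar u,r^+]=\frac14\delta'|\bar u_{yy}|^{1/2}$, so $r^+$ satisfies $(D_{\nu'})$ for all small $\nu'$. For small $\delta$ we also have
\begin{equation}\label{order}
r^\pm\le r-\delta''e^{Kt},\qquad\tfrac45r^+\le r^-,\qquad(r^--\delta'')(r+\eps)\ge r^2,\qquad r^+\le r^--\delta''\ \text{ where }q=0 .
\end{equation}

Apply Theorem \ref{general} with the strict subsolution $r-\frac14\delta''e^{K(t-T)}$. On a ball $\mathcal B\subset Y_{r_0}$ centred at $0$, solutions exist on $[0,T]$ and depend in a Lipschitz way on $w_0$ for the norm $\norm\cdot_{r-\delta''/2,3}$. This is the first assertion.

We shrink $\mathcal B$ so that the mean of any two of these solutions has the following properties. It is bounded in $\M_{r-\delta''}$, and its residual is as small as Theorem \ref{uniform} and Proposition \ref{linear} require. It satisfies the conditions above for the three radius functions, with a fixed $\nu'$. Finally, the set $\Sigma$ associated with $r^+$ is contained in $\Sigma'$.

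{\it Step (ii). High frequency perturbations.} The sets
\[
\mathcal F_N=\{w_0\in\mathcal B:\ |u(T)|_{r+\eps,V}\le N\}
\]
are closed in $\mathcal B$. We must show that they have empty interior.

Let $\chi\in C_c^\infty(0,\infty)$ equal $1$ near $a(0,x_0)$. Let $\varphi(x)$ be of Gevrey class $3/2$, equal to $1$ near $x_0$ and supported where $q(0,\cdot)=1$. With $G_k$ from Lemma \ref{ineq}(iii), put
\[
\phi_k=G_k(r_0)^{-1}\varphi(x)\chi(y)\cos\big(k(x-x_0)\big).
\]
By Lemma \ref{ineq}, the sequence $\phi_k$ is bounded in $Y_{r_0}$, and
\[
\norm{\phi_k}_{r^-,3}\le Ce^{-\delta\sqrt k},\qquad\norm{\phi_k}_{r^+,3}\le Cg_k,\qquad g_k:=\frac{G_k((1-\delta')r_0)}{G_k(r_0)}\asymp e^{-\delta\sqrt k/5}.
\]

Suppose that $w_0$ is an interior point of $\mathcal F_N$. Then $w_0+\varkappa\phi_k\in\mathcal F_N$ for some $\varkappa>0$ and all $k$. Let $\varkappa w^k$ be the difference of the solutions generated by $w_0+\varkappa\phi_k$ and $w_0$. By \eqref{mean}, $w^k$ solves \eqref{lin} around their mean $u^k$, with datum $\phi_k$. Let $\Phi^k$ be the corresponding solution of \eqref{sys}. Proposition \ref{linear}, used with $r^-$ and with $r-\delta''e^{Kt}$, gives
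\begin{equation}\label{upper}
\tn{\Phi^k}_{r^-}+\norm{w^k}_{r^--\delta'',3}\le Ce^{-\delta\sqrt k},\qquad\tn{\Phi^k}_{r^+}+\norm{w^k}_{r^+,3}\le C .
\end{equation}
In particular $\mathfrak e(u^k)\to0$.

We now estimate $w^k(T)$ on $\Sigma'$. For $|x-x_T|\ge l'$ we have $q(T,x)=0$, so \eqref{order} and \eqref{upper} apply directly. For $|x-x_T|\le l'$ we take the geometric mean of \eqref{upper} and the bound $|w^k(T)|_{r+\eps,V}\le2N/\varkappa$, and use \eqref{order}. In both cases we get $|w^k(T)|_{r^+,\Sigma'}\le Ce^{-\delta\sqrt k/2}$. Interpolating in $y$ with the bound for $w^k_{yy}$ gives $|w_y^k(T)|_{r^+,\Sigma'}\le Ce^{-\delta\sqrt k/4}$.

These two terms and $\tn{\Phi^k}_{4r^+/5}$ are $o(g_k)$. Theorem \ref{uniform}(ii) therefore yields
\[
\tn{\Phi^k}_{r^+}\le C_2g_k .
\]

{\it Step (iii). Contradiction.} The pairs $\Phi^k/(C_2g_k)$ satisfy \eqref{seq} for the radius $r^+$ and $m=\lfloor(1-\delta')r_0\sqrt k\rfloor$. If $\mathcal B$ is small, $\p_y(\bar u(0)+w_0)(x_0,\cdot)$ has a zero $y_*$ so close to $a(0,x_0)$ that $\chi=1$ near $y_*$. This point is also a zero of $\p_yu^k(0,x_0,\cdot)$ for every $k$. We rescale as in Section \ref{secresc} at the point $(0,x_0,y_*)$. Then $\alpha=1$, $\beta\ne0$, $H>0$, and the range of $s$ tends to $[0,\infty)$.

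By Lemma \ref{ineq}(iii), $c_m(r^+(0))k^m=G_k((1-\delta')r_0)$, and $kr^+(0)^2/m^2\to1$. Along a subsequence on which $m$ is constant modulo $4$, the initial values thus converge:
\[
\Psi_j^k(0,\xi,\zeta)\to C_2^{-1}\langle y_*\rangle^\gamma\Big(\cos\big(\xi+(m+j)\tfrac\pi2\big),\ 0\Big).
\]
Lemma \ref{limit} produces a bounded solution $\psi$ of \eqref{model} on $[0,\infty)$ with $\psi(0)=(A,0)$, where $A\ne0$ is constant. This contradicts the last assertion of Lemma \ref{liouville}. Hence each $\mathcal F_N$ is nowhere dense. \qed

\begin{remark}\label{remsub}
The proof applies unchanged in any closed subspace of $Y_{r_0}$ that contains all $\phi_k$. An example is the space of products $g(x)\chi(y)$, with $\chi$ as above and $g$ supported in $[x_0-1,x_0+1]$.
\end{remark}

\section{Proof of the main result Theorem \ref{main}}\label{secmain}

\subsection{The shear flow}

\begin{proof}[Proof of Proposition \ref{shear}]
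Extend $\omega^s=u^s_y$ evenly to $y\in\R$. For $t>0$ it is a positive multiple of $I(y/2t)$, where
\[
I(\zeta)=\int_\R e^{\zeta y'-y'^2/4t}\omega^s(0,y')\,dy' .
\]
The function $(y'^2-y_0^2)\omega^s(0,y')$ has a constant sign, so $(\p_\zeta-y_0)(\p_\zeta+y_0)I$ has no zero. By Rolle's theorem, $I$ has at most two real zeros counted with multiplicity. Since $\omega^s(t,\cdot)$ is even, if it changes sign then its zeros are $\pm a(t)\neq0$ and they are simple.

The set of times at which it changes sign is relatively open and contains $0$. By the maximum principle, this set is an interval $[0,t_1)$. The implicit function theorem gives $a\in C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The function $\kappa$ is bounded and upper semicontinuous, because $u^s_{yy}\to0$ uniformly as $y\to\infty$. So there is a continuous function $\tilde\kappa>\kappa$ on $[0,T]$ with $\frac14\int_0^T\tilde\kappa<r_0-r_1$. Put $r(t)=r_0-\frac14\int_0^t\tilde\kappa$. Then
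\[
H[u^s,r]=\tfrac14\big(|u^s_{yy}|^{1/2}-\tilde\kappa\big)
\]
is negative at all critical points and at $y=\infty$. By compactness, $r$ is a strict subsolution. Theorem \ref{general} with $\theta=r_1/r(T)$ gives the result.
\end{proof}

\subsection{Solutions near the shear flow}
From now on Assumption \ref{ass} holds and $T<t_1$. We measure the distance between solutions on $[0,T]$ by the supremum norms of the derivatives $\p_x^i\p_y^j$ with $i\le2$ and $j\le3$.

A solution $\bar u$ near $u^s$ has a curve $y=\bar a(t,x)$ of non-degenerate critical points near $y=a(t)$. Let $X(t,x_0)$ be the flow of the velocity $\bar u(t,x,\bar a(t,x))$, and let $J=\p X/\p x_0$. Evaluating $\bar u_{yy}$ on the curve above $X(t',x_0)$, define
\[
\bar\Lambda(t,x_0)=\frac14\int_0^t|\bar u_{yy}|^{1/2}J^{-1/2}\,dt',\qquad\Lambda^*(\bar u)=\sup_{x_0}\bar\Lambda(T,x_0).
\]
The solution of $H[\bar u,r]=0$ on the curve, with a constant initial value $R$, is
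\begin{equation}\label{explicit}
r\big(t,X(t,x_0)\big)=J(t,x_0)^{1/2}\big(R-\bar\Lambda(t,x_0)\big).
\end{equation}

\begin{lemma}\label{near}
There are an open neighbourhood $\mathcal N$ of $u^s$ and $c_*>0$ such that $\Lambda^*$ is continuous on $\mathcal N$ and the following holds for $\bar u\in\mathcal N$ and $\Lambda^*(\bar u)<R\le\Lambda(T)+2$. The function \eqref{explicit} is a radius function that satisfies (a)--(c) of Theorem \ref{optimal}, and
\[
r(t,x)\ge c_*(T-t),\qquad\inf_xr(T,x)\le2\big(R-\Lambda^*(\bar u)\big).
\]
\end{lemma}

\begin{proof}
We have $\bar a_x=-\bar u_{xy}/\bar u_{yy}$. So the restrictions of $\bar u$, $\bar u_x$ and $\bar u_{yy}$ to the curve have bounded and uniformly continuous $x$-derivatives, which tend to zero as $\bar u\to u^s$. Hence $r$ has uniformly continuous first derivatives. As $\bar u\to u^s$, we have $J\to1$ uniformly and $r\to R-\Lambda(t)$ in $C^1$, uniformly in $R$. Continuity of $\Lambda^*$ is clear from its definition.

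Let $c_*=\frac18\min_{[0,T]}\kappa>0$. For $\mathcal N$ small we have $r_t\le-c_*$ and $\frac12\le J^{1/2}\le2$. This gives $\inf r>0$ and the two inequalities. Conditions (a) and (b) hold for small $l$ and $\nu$.

Choose $Y$ such that $|u_{yy}^s|^{1/2}\le c_*$ for $y\ge Y$. Outside the strip and for $y\le Y$, the function $|u^s_y|$ has a positive lower bound. So for small $\nu$ and $\mathcal N$, the points in (c) lie in $\{y\ge Y\}$, and there $H[\bar u,r]\le-c_*/2$.
\end{proof}

The cases of equality in Theorem \ref{main} are reduced to strict inequalities by the next lemma.

\begin{lemma}\label{equality}
There are shear flows $\bar u\in\mathcal N$ with $\Lambda^*(\bar u)>\Lambda(T)$ and $\bar u(0)-u^s(0)$ arbitrarily small in $Y_{r_0}$.
\end{lemma}

\begin{proof}
Let $\chi_0\in C_c^\infty([0,\infty))$ equal $1$ on $[0,1]$. Let $g$ solve the Dirichlet heat equation with datum $(1-\chi_0(y/Y))u^s(0,y)$. Then $\bar u=(1+\iota)u^s-\iota g$ is a shear flow, and
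\[
\bar u(0)-u^s(0)=\iota\chi_0(y/Y)u^s(0).
\]
Let $\epsilon_Y$ be the supremum of $|g_y|+|g_{yy}|$ near the curve $y=a(t)$, $0\le t\le T$. It tends to zero as $Y\to\infty$. Since the critical point is non-degenerate and $u^s_{yy}$ is Lipschitz in $y$,
\[
\Lambda^*(\bar u)\ge(1+\iota)^{1/2}\big(\Lambda(T)-C\iota\epsilon_Y\big).
\]
We fix $Y$ large and let $\iota\to0^+$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii) and (iii)}
For (ii), take $\bar u=u^s$ if $r_1>r_0-\Lambda(T)$, and otherwise take $\bar u$ from Lemma \ref{equality}. In both cases we can arrange that $0<r_0-\Lambda^*(\bar u)<r_1$. The function $r=r_0-\bar\Lambda(t)$ satisfies (a)--(c) of Theorem \ref{optimal}, by the proof of Lemma \ref{near}; here $r$ does not depend on $x$, so no bound on $r_0$ is needed. Apply that theorem with a small $\eps\le r_1-r(T)$. The complement of a meagre set is dense, so it contains arbitrarily small perturbations. This proves (ii).

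For (iii), let $\eta>0$. In the same way we choose a shear flow $u^0\in\mathcal N$ with
\[
r_0<\Lambda^*(u^0)\le\Lambda(T)+1,\qquad\norm{u^0(0)-u^s(0)}_{r_0,3}\le\eta,
\]
and we put $R_0=\Lambda^*(u^0)+1$. We construct solutions $u^j\in\mathcal N$ on $[0,T]$ and non-increasing numbers $R_j$ such that
\[
r_0<\Lambda^*(u^j)<R_j\le\Lambda^*(u^j)+2^{-j},\qquad\sem{u^j(0)}_{R_j}<\infty .
\]

Given $u^j$ and $R_j$, let $r^j$ be the function \eqref{explicit}. By Lemma \ref{near}, $r^j(T,\cdot)<3\cdot2^{-j}$ in a neighbourhood $V$ of some point of the critical curve. Apply Theorem \ref{optimal} with $\eps=\min(2^{-j},\frac12\inf r^j)$. It gives solutions $u^{j+1}$ on $[0,T]$ with $|u^{j+1}(T)|_{2^{2-j}}=\infty$, for which
\[
\norm{u^{j+1}(0)-u^j(0)}_{R_j,3}\qquad\text{and}\qquad\norm{u^{j+1}-u^j}_{r^j/2,3}
\]
are as small as we please. In particular there are an order $m_j$ and a point $p_j$ with
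\begin{equation}\label{bad}
c_{m_j}(2^{2-j})\,\big|\p_x^{m_j}u^{j+1}(T,p_j)\big|\ge j+1 .
\end{equation}
We take the two norms so small that the following conditions hold:
\begin{itemize}
\item they are at most $2^{-j}\eta$ and $2^{-j}$ respectively;
\item $u^{j+1}\in\mathcal N$ and $r_0<\Lambda^*(u^{j+1})<R_j$;
\item $\sup|\p_x^m(u^{j+1}-u^j)|\le2^{-j}$ for $m\le j$;
\item $c_{m_i}(2^{2-i})\sup|\p_x^{m_i}(u^{j+1}-u^j)|\le2^{-j}$ for $i<j$.
\end{itemize}
The induction continues with $R_{j+1}=\min\big(R_j,\Lambda^*(u^{j+1})+2^{-j-1}\big)$.

The sequence $u^j$ converges uniformly on $Q$, with all its $x$-derivatives, to a function $u$. Since $R_j>r_0$, we have $\norm{u(0)-u^s(0)}_{r_0,3}\le3\eta$. Since $r^j\ge c_*(T-t)$, the function $u$ is a solution on $[0,T']$ for each $T'<T$. By \eqref{bad} and the last condition in the list,
\[
c_{m_i}(2^{2-i})\,|\p_x^{m_i}u(T,p_i)|\ge i\qquad\text{for all }i .
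\]
Hence $|u(T)|_r=\infty$ for every $r>0$. A solution on $[0,T]$ with the same datum would coincide with $u$ for $t<T$ by uniqueness, and at $t=T$ by continuity. So there is no such solution. \qed

\begin{remark}\label{remX}
When the inequalities are strict, we may start from $u^s$ itself and use Remark \ref{remsub} at each step, with one function $\chi$ equal to $1$ near $y_0$. The perturbation is then $\sum_jg_j(x)\chi(y)$, where each $g_j$ is supported in an interval of length $2$ and $\sum_j|g_j|_{r_0}$ is arbitrarily small. It vanishes near the wall, and it is small in the space $X_{\rho,2}$ of \cite{LY} for any given $\rho<r_0^2$.
\end{remark}

\appendix

\section{Some inequalities}

\begin{lemma}[Gevrey norms]\label{ineq}
\begin{enumerate}[(i)]
\item For $k=0,1,2$,
\[
\sum_{k\le i\le m/2}\binom mi^{-1}(i+1)^3\Big(\frac74\Big)^i\le\frac C{(m+1)^k}.
\]
\item For a radius function $r$ and $0<\delta<1$,
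\[
|fg|_r\le C\big(|f|_r|g|_{4r/5}+|f|_{4r/5}|g|_r\big),\quad|f_x|_{(1-\delta)r}\le C\delta^{-2}|f|_r,\quad|\p_y^{-1}f|_r\le C\norm f_r .
\]
The first inequality also holds for the norms restricted to any set.
\item For a constant $r>0$ and $k\geq1$, the maximum $G_k(r)=\max_mc_m(r)k^m=|\cos kx|_r$ is attained at $m=\lfloor r\sqrt k\rfloor$, and $G_k(r)\asymp k^{-1/2}e^{2r\sqrt k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\max(k,1)\le i\le m/2$ we have $\binom mi\ge(m/i)^i\ge(m/i)^k2^{i-k}$, which gives (i). The product rule follows from (i), from $c_i(r)=(25/16)^ic_i(4r/5)$, and from
\[
c_m(fg)^{(m)}=\sum_i\binom mi^{-1}\big(c_if^{(i)}\big)\big(c_{m-i}g^{(m-i)}\big).
\]
The other two bounds use $\sup_m(m+1)^2(1-\delta)^{2m}\le C\delta^{-2}$ and $\gamma>1$. Part (iii) follows from Stirling's formula.
\end{proof}

In the next lemma $y\in\R$, time ranges over a bounded interval, and $\norm\varphi_*$ denotes the supremum of $\wy^\gamma|\varphi|$, or of $|\varphi|$, at a fixed time.

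\begin{lemma}[Parabolic estimates]\label{heat}
\begin{enumerate}[(i)]
\item Let $\varphi$ be bounded, $(\p_t-\p_y^2)\varphi=S$, $0<h\le1$ and $J=[t-h^2,t]\cap[0,t]$. Then
\[
\norm{\varphi_y(t)}_*\le Ch^{-1}\sup_J\norm\varphi_*+Ch\sup_J\norm S_*+C\mathbf 1_{t<h^2}\norm{\varphi_y(0)}_* .
\]
\item Let $\mathfrak B$ be a Banach algebra of functions of $x$ whose norm controls the supremum norm. Let $v$ be bounded with values in $\mathfrak B$ and Lipschitz in $y$. Let $\varphi$ be a bounded distributional solution of $(\p_t-\p_y^2+v\p_y)\varphi=S$ on $[t_0,t]$. With the norm of $\mathfrak B$ in place of the absolute value,
\[
\norm{\varphi_y(t)}_*\le C(t-t_0)^{-1/2}\norm{\varphi(t_0)}_*+C\sup\norm S_* .
\]
The first term on the right may be replaced by $C\norm{\varphi_y(t_0)}_*$. If in addition $\varphi_y(t_0)$ is uniformly continuous, then so is $\varphi_y$.
\item Let $\varphi$ be a bounded classical solution of $(L-\iota\p_x^2+K)\varphi=S$ with constants $\iota,K\ge0$. Then, with $C$ independent of $\iota$ and $K$,
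\[
\norm{\varphi(t)}_*\le C\norm{\varphi(0)}_*+C\int_0^te^{-K(t-t')}\norm{S(t')}_*\,dt' .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The heat semigroup satisfies
\[
\norm{e^{t\p_y^2}g}_*+t^{1/2}\norm{\p_ye^{t\p_y^2}g}_*\le C\norm g_* ,
\]
and (i) follows from Duhamel's formula. For (ii), the Volterra equation
\[
\varphi_y(t)=\p_ye^{(t-t_0)\p_y^2}\varphi(t_0)+\int_{t_0}^t\p_ye^{(t-t')\p_y^2}(S-v\varphi_y)\,dt'
\]
is solved by iteration, and this produces a solution with the stated bounds. The integral term is H\"older continuous. For each $x$, bounded solutions are unique, as one sees by writing $v\varphi_y=(v\varphi)_y-v_y\varphi$ in Duhamel's formula. Part (iii) is the maximum principle for operators with bounded coefficients, together with $|L\wy^{-\gamma}|\le C\wy^{-\gamma}$.
\end{proof}

\section{Auxiliary functions}

\begin{lemma}\label{identities}
Let $u$ be an approximate solution. Let $F=\p_y^{-1}\U$, $w=\lambda+\omega F$, $z=-\p_y^{-1}w_x$ and $Z=(L+u_x)F+z$. Then
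\begin{gather*}
Z_y=L\U-\lambda_x,\qquad Z|_{y=0}=-\U_y|_{y=0},\\
(L+u_x)w+z\omega=(L+u_x)\lambda-2\omega_y\U+E_yF+\omega Z,\\
\omega w_y-\omega_yw=\omega\lambda_y-\omega_y\lambda+\omega^2\U .
\end{gather*}
\end{lemma}

\begin{proof}
Since $v_y=-u_x$, we have $\p_y(L+u_x)F=L\U+(\omega F)_x$. Also $z_y=-\lambda_x-(\omega F)_x$. Adding these gives the first identity. The second holds because $u,v,F,z$ vanish at $y=0$. The third follows from
\[
L(\omega F)=\omega LF+FL\omega-2\omega_y\U,\qquad L\omega=E_y .
\]
The last one follows from $w_y=\lambda_y+\omega_yF+\omega\U$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} D. Albritton and R. Beekie, \emph{Sharp uniform-in-diffusivity mixing rates for passive scalars in parallel shear flows}, arXiv:2511.18536.

\bibitem{AWXY} R. Alexandre, Y.-G. Wang, C.-J. Xu and T. Yang, \emph{Well-posedness of the Prandtl equation in Sobolev spaces}, J. Amer. Math. Soc. 28 (2015), 745--784.

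\bibitem{Bo} L. S. Boulton, \emph{Non-self-adjoint harmonic oscillator, compact semigroups and pseudospectra}, J. Operator Theory 47 (2002), 413--429.

\bibitem{DK1} F. De Anna and J. Kortum, \emph{Linear instability of the Prandtl equations via hypergeometric functions and the harmonic oscillator}, arXiv:2503.02417.

\bibitem{DK2} F. De Anna and J. Kortum, \emph{Hadamard ill-posedness of the linearised Prandtl equations in Gevrey spaces}, arXiv:2606.13542.

\bibitem{DG} H. Dietert and D. G\'erard-Varet, \emph{Well-posedness of the Prandtl equations without any structural assumption}, Ann. PDE 5 (2019), Art. 8.

\bibitem{GD} D. G\'erard-Varet and E. Dormy, \emph{On the ill-posedness of the Prandtl equation}, J. Amer. Math. Soc. 23 (2010), 591--609.

\bibitem{GM} D. G\'erard-Varet and N. Masmoudi, \emph{Well-posedness for the Prandtl system without analyticity or monotonicity}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 48 (2015), 1273--1325.

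\bibitem{LMY} W.-X. Li, N. Masmoudi and T. Yang, \emph{Well-posedness in Gevrey function space for 3D Prandtl equations without structural assumption}, Comm. Pure Appl. Math. 75 (2022), 1755--1797.

\bibitem{LY} W.-X. Li and T. Yang, \emph{Well-posedness in Gevrey function spaces for the Prandtl equations with non-degenerate critical points}, J. Eur. Math. Soc. 22 (2020), 717--775; arXiv:1609.08430.

\bibitem{MW} N. Masmoudi and T. K. Wong, \emph{Local-in-time existence and uniqueness of solutions to the Prandtl equations by energy methods}, Comm. Pure Appl. Math. 68 (2015), 1683--1741.

\bibitem{Moser} J. Moser, \emph{A new technique for the construction of solutions of nonlinear differential equations}, Proc. Nat. Acad. Sci. U.S.A. 47 (1961), 1824--1831.

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{Roe} J. Roe, \emph{A characterization of the sine function}, Math. Proc. Cambridge Philos. Soc. 87 (1980), 69--73.

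\bibitem{SC} M. Sammartino and R. E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space. I. Existence for Euler and Prandtl equations}, Comm. Math. Phys. 192 (1998), 433--461.

\bibitem{WWZ} C. Wang, Y. Wang and P. Zhang, \emph{On the global small solution of 2-D Prandtl system with initial data in the optimal Gevrey class}, arXiv:2103.00681.

\end{thebibliography}

\end{document}
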